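\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphcor}[alphthm]{Corollary}
\theoremstyle{definition}
\newtheorem*{quest*}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\estab}{\mathbb{G}}
\newcommand{\stab}{\mathbb{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
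\newcommand{\mm}{/\!/}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\map}{map}

\title{Duals of higher real $K$-theories at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$ and height $h$, we determine the finite subgroups $F$ of the Morava stabilizer group for which $E_h^{hF}$ is $K(h)$-locally Spanier--Whitehead self-dual up to a suspension, and we compute the shift. Self-duality holds exactly when $F\cap\stab_h$ has no element of order $p^2$, or $h$ is $p(p-1)$ or $2p(p-1)$, or $(p,h)$ is $(2,8)$ or $(3,18)$. The main step is to find all complex representations of a cyclic $p$-group that are periodicities of $E_h$. They are the ones whose eta invariants on certain lens spaces are integers.
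\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article determines which higher real $K$-theories are self-dual. Fix a prime $p$ and a height $h\geq1$. Let $E=E_h$ be a Lubin--Tate spectrum, with extended Morava stabilizer group $\estab_h$ and small stabilizer group $\stab_h$. The \emph{higher real $K$-theories} are the spectra $E^{hF}$ for finite $F\leq\estab_h$. They are the terms in the known finite resolutions of the $K(h)$-local sphere, and the symmetry of those resolutions reflects their behavior under the duality $D=\map(-,L_{K(h)}S)$.

The first examples to be computed were all self-dual. Hahn--Mitchell \cite{HM} treated $\mathrm{KO}$. Behrens \cite{Beh} and Bobkova \cite{Bob} found the shift $44$ at height $2$, for $p=3$ and $p=2$ respectively. Beaudry--Goerss--Hopkins--Stojanoska \cite{BGHS} treated height $p-1$, and the group $C_2$ at every height. Their work, with a theorem of Clausen \cite{Cla}, identifies $DE$ equivariantly with $\Sigma^{-\lieg}E$, where $\lieg$ is the adjoint representation. At $p=2$, Moreno Del Angel \cite{Mor} combined this with slice computations. He proved self-duality for $C_4$ at heights $2$, $4$ and $8$, showed that $DE_4^{hC_8}\simeq\Sigma^{112}E_4^{hC_8}$, and raised the following question.

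\begin{quest*}[{\cite[Question A]{Mor}}]
Given $h$ and $F$, is $DE$ an integer suspension of $E$ as an $F$-spectrum?
\end{quest*}

We answer it for all $p$, $h$ and $F$. As in \cite{Mor}, call $E$ \emph{good} if its formal group is defined over $\F_p$ and has all of its automorphisms over the residue field of $E$, which is finite. Put
\[
f_j=\frac{h}{p^{j-1}(p-1)},\qquad c_n=\sum_{j=1}^n p^{\,f_1-f_j+j-1}.
\]
The numbers $f_1,\dots,f_n$ are integers whenever $\stab_h$ has an element of order $p^n$.

\begin{alphthm}\label{A}
Let $E$ be good, let $F\leq\estab_h$ be finite, and let $F_0=F\cap\stab_h$ have order $p^nd$ with $d$ prime to $p$.
\begin{enumerate}
\item[(a)] The spectrum $DE^{hF}$ is a suspension of $E^{hF}$ if and only if $F_0$ has no element of order $p^2$, or
\[
h\in\{p(p-1),\,2p(p-1)\},\qquad\text{or}\qquad (p,h)\in\{(2,8),(3,18)\}.
\]
\item[(b)] Suppose that the Sylow $p$-subgroup of $F_0$ is cyclic. Then $DE^{hF}\simeq\Sigma^sE^{hF}$ if and only if $s\equiv-h^2\pmod{2d}$ and, when $n\geq1$,
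\[
c_ns+f_1^2\in 2p^{f_1+n}\Z_p.
\]
\end{enumerate}
For every $s$, an equivalence of spectra $DE^{hF}\simeq\Sigma^sE^{hF}$ exists if and only if an $F$-equivalence $DE\simeq\Sigma^sE$ does.
\end{alphthm}

The only self-dual case outside (b) is the quaternion case at $(p,h)=(2,2)$, where Bobkova's shift applies. The first theories that fail to be self-dual are $E_6^{hC_4}$ at $p=2$, $E_{24}^{hC_9}$ at $p=3$, and $E_{3p(p-1)}^{hC_{p^2}}$ at $p\geq5$. Figure \ref{table} lists some shifts.\footnote{At $(p,h)=(3,2)$ the congruences give Behrens' value $44$. The odd-primary entries of the table in \cite{Mor} do not agree with that value and appear to be misprinted.}

\begin{figure}[ht]
\begin{tabular}{|c|c|c|c|c|}
\hline
$p$ & $h$ & $F$ & $s$ & modulo\\
\hline\hline
odd & $f(p-1)$ & $C_p$ & $f^2(p^{f+1}-1)$ & $2p^{f+1}$\\
odd & $p(p-1)$ & $C_{p^2}$ & $p^{p+2}-p^2$ & $2p^{p+2}$\\
odd & $2p(p-1)$ & $C_{p^2}$ & $4p^{2p+1}-4p^2$ & $2p^{2p+2}$\\
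$3$ & $18$ & $C_{27}$ & $3^{11}-81$ & $2\cdot3^{12}$\\
$2$ & $4$ & $C_8$ & $112$ & $256$\\
$2$ & $8$ & $C_{16}$ & $1984$ & $8192$\\
\hline
\end{tabular}
\caption{Some values of $s$ with $DE^{hF}\simeq\Sigma^sE^{hF}$.}\label{table}
\end{figure}

A virtual representation $V$ of $G$ is a \emph{periodicity} if $S^V\wedge E\simeq E$ as $G$-equivariant $E$-modules. Theorem \ref{A} comes from an exact description of the periodicities. The strongest earlier result that we know of is due to Duan--Hill--Li--Liu--Shi--Wang--Xu \cite{DHL}. They construct a subgroup of finite index in the lattice of periodicities at $p=2$, and leave the full lattice open.

\begin{alphthm}\label{B}
Let $E$ be good or have residue field $\overline\F_p$. Let $G\leq\stab_h$ be cyclic of order $p^n$, and let $G_j$ be its subgroup of order $p^j$. A virtual complex representation $V$ of $G$, with character $\chi_V$, is a periodicity if and only if the numbers
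\[
\eta_j(V)=\frac1{p^j}\sum_{i=1}^{j}\ \frac{1}{p^{f_i}}\sum_{g\in G_i\setminus G_{i-1}}\chi_V(g),\qquad 1\leq j\leq n,
\]
are all integers.
\end{alphthm}

The sum $\eta_j(V)$ is the usual expression for an eta invariant of a lens space $S^{2h-1}/G_j$ \cite{APS}. We use only the formula.

\begin{alphcor}\label{C}
In the setting of Theorem \ref{A}, suppose that the Sylow $p$-subgroup of $F_0$ is cyclic and nontrivial. Then the least period of $E^{hF}$ is $2|F_0|\,p^{h/(p-1)}$.
\end{alphcor}

At $p=2$, it was shown in \cite{DHL} that this number is a period.

The methods of \cite{Mor,DHL} rely on Real bordism, so they are confined to $p=2$. We construct periodicities in Section \ref{upper} from the chromatic tower of $\mathrm{gl}_1E$. The comparison of $\mathrm{gl}_1E$ with its $L_h$-localization comes from the orientation theory of Ando--Hopkins--Rezk \cite{AHR}.

Showing that there are no further periodicities takes Sections \ref{gens} and \ref{lower}. We first construct a $\mu_p$-orientation of $E$ in the sense of Hahn--Senger--Wilson \cite{HSW}, who did so at height $p-1$. It yields generators of $E_*$ of the kind predicted by Hill--Hopkins--Ravenel (see \cite[\S1.2]{HSW}) and known at $p=2$ from \cite{HHR,BHSZ}. We then alternate Tate constructions with truncations. This replaces the geometric fixed points of the slice tower. The differentials that we find follow the pattern of the slice differentials theorem \cite{HHR} and of the Hopkins--Miller computation at height $p-1$ (see \cite{Nave}).

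\subsection*{Notation \& conventions}
All equivariant spectra are Borel. We write $k$ for the residue field of $E$, $\m$ for the maximal homogeneous ideal of $E_*$, and $\mathbb D$ for the division algebra containing $\stab_h$. The complex regular representation is $\rho$. Transfers and traces are written $\tr$, and multiplicative norms $N$. Completions of graded rings are taken degreewise. The symbol $\doteq$ means equality up to a factor in $\F_p^\times$.

\section{The equivariant dual and Sylow subgroups}

\subsection{The dualizing representation}

\begin{thm}[{\cite[Theorem 11.16, Proposition 9.14]{BGHS}, \cite{Cla}}]\label{dual}
Let $E$ be good. There is a $p$-complete sphere $S^\lieg$ of dimension $h^2$ with an action of $\estab_h$, and an equivariant $K(h)$-local equivalence $DE\simeq S^{-\lieg}\wedge E$. The action on the homology of $S^\lieg$ is the determinant of the conjugation action on $\mathbb D$. Suppose that a finite group $G\leq\stab_h$ preserves a finitely generated subgroup $L$ of the maximal order with $\Q_p\otimes L\cong\mathbb D$. Then $S^\lieg$ is $G$-equivalent to the $p$-completion of $S^{\mathbb R\otimes L}$.
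\end{thm}

By $K(h)$-local Tate vanishing \cite{GS,HS}, $D(E^{hF})\simeq(DE)^{hF}$.

If $G$ is a cyclic $p$-group, its representations over $\Q_p$ are defined over $\Q$, so $L$ exists. We write $\lieg=\mathbb R\otimes L$. This representation has determinant $1$ and character $\operatorname{Trd}(g)\operatorname{Trd}(g^{-1})$. An element of order $p^j>1$ has reduced characteristic polynomial $\Phi_{p^j}^{f_j}$. Hence
\begin{equation}\label{char}
\chi_\lieg(g)=\begin{cases}f_1^2&\text{if $g$ has order $p$,}\\0&\text{if $g$ has order greater than $p$.}\end{cases}
\end{equation}
For $p=2$ this is \cite[Theorem A]{Mor}.

\subsection{Reduction to a $p$-group}

\begin{lem}\label{trace}
For any $E$ and finite $F\leq\estab_h$, the ring $MU_0E$ has an element of trace $1$. Consequently, an $MU_*E$-module with a semilinear $F$-action has no higher $F$-cohomology.
\end{lem}
\begin{proof}
By the Galois theory of commutative rings, it suffices to show that for $g\neq1$ the elements $ga-a$ generate the unit ideal of $MU_*E$. Otherwise they generate a proper homogeneous ideal, whose intersection with $E_*$ lies in $\m$. An orientation $x$ of $E$ is a power series in the orientation of $MU$, and $g$ fixes the latter. So the ideal contains the coefficients of $gx-x$. Then $g$ acts trivially on $E^*(\mathbb{CP}^\infty)/\m$, which forces $g=1$.
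\end{proof}

\begin{prop}\label{descent}
Let $E$ be good, and let $\overline E$ be its extension to the residue field $\overline\F_p$. Let $P$ be the Sylow $p$-subgroup of $F_0$. For an $F$-equivariant $E$-module $M$ whose underlying module is a suspension of $E$, the following are equivalent.
\begin{enumerate}
\item $M\simeq E$ as $F$-equivariant modules.
\item $M^{hF}\simeq E^{hF}$ as spectra.
\item $M$ is even, $F_0$ acts trivially on $\pi_0M/\m$, and $\overline E\wedge_EM\simeq\overline E$ as $P$-equivariant modules.
\end{enumerate}
\end{prop}
\begin{proof}
Condition (1) says that some element of $\pi_0M^{hF}$ generates $\pi_*M$. It implies (2) and (3).

Assume (2), and let $x\in\pi_0M^{hF}$ correspond to $1$. Its Hurewicz image in $K(h)_*(M^{hF})$ is nonzero. Tate vanishing gives $K(h)\wedge M^{hF}\simeq(K(h)\wedge M)^{hF}$, so $K(h)_*(M^{hF})$ injects into $K(h)_*M$ by Lemma \ref{trace}. As $\m$ annihilates $K(h)_*M$, the image of $x$ is not in $\m\,\pi_*M$. It is therefore a generator.

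Assume (3). Norms show that every element of $\overline\F_p$ lifts to $\pi_0\overline E^{hP}$, and likewise for $k$ and $E$. Lifting a $k$-basis of $\overline\F_p$ exhibits $\overline E$ as a $P$-equivariant $K(h)$-local sum of copies of $E$. One of the projections carries an equivariant generator of $\overline E\wedge_EM$ to a generator $x\in\pi_0M^{hP}$. For $c\in\pi_0E^{hP}$, the reduction of $\tr_P^F(cx)$ modulo $\m$ is
\[
[F_0:P]\sum_{\sigma\in F/F_0}\sigma(\bar c)\,\sigma(\bar x).
\]
By independence of field automorphisms, this is nonzero for some $\bar c\in k$.
\end{proof}

In Sections \ref{upper}--\ref{lower} we take $k=\overline\F_p$.

\section{A source of periodicities}\label{upper}

We use three known results.
\begin{enumerate}
\item[(i)] The fiber of $\mathrm{gl}_1E\to L_h\mathrm{gl}_1E$ has no homotopy above degree $h$ \cite[Theorem 4.11]{AHR}.
\item[(ii)] The monochromatic layers satisfy $M_i\mathrm{gl}_1E\simeq M_iE$ equivariantly for $i\geq1$. This follows by applying the Bousfield--Kuhn functor \cite{Kuhn} to the equivariant equivalence $x\mapsto x-1$ of base point components.
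\item[(iii)] The complex $J$-homomorphism $ku\to\mathrm{pic}(E)$ is null as a map of spectra \cite[Theorems F and G]{BSY}.
\end{enumerate}

\begin{thm}\label{cube}
Let $L_0,\dots,L_h$ be one-dimensional complex representations of a finite group $G\leq\stab_h$. Then $\prod_{i=0}^h(1-L_i)$ is a periodicity.
\end{thm}
\begin{proof}
For a $G$-spectrum $Y$, let $\Fil^sY$ be the fiber of the restriction of $Y^{hG}$ to the $(s-1)$-skeleton of $EG$. Say that $Y$ has \emph{exponent} $r$ if all the maps $\Fil^{s+r}Y\to\Fil^sY$ vanish on homotopy. Exponents add in extensions. If $\pi_*Y$ has no higher cohomology, the spectral sequence of $\Fil^sY$ is concentrated in filtration $s$ from the second page on, so $Y$ has exponent $1$.

Put $U=\Sigma\mathrm{gl}_1E$ and $Y=\map(ku,U)$. The spectrum $\map(ku,L_hU)$ has $h+1$ layers $\map(ku,M_iU)$, for $0\leq i\leq h$. The layer with $i=0$ is rational. By (ii) the others are equivariant $ku\wedge E$-modules, to which Lemma \ref{trace} applies. So $\map(ku,L_hU)$ has exponent $h+1$. By (i), the fiber $Y'$ of $Y\to\map(ku,L_hU)$ has no homotopy above degree $h+1$, so $\pi_0\Fil^{h+2}Y'=0$. It follows that
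\[
\pi_0\Fil^{2h+3}Y\longrightarrow\pi_0\Fil^{h+2}Y
\]
is zero.

Since $E$ is $2$-periodic, the equivariant map $ku\to\mathrm{pic}(S)\to\mathrm{pic}(E)$ lands in the connected cover $U$. It defines a class $J\in\pi_0Y^{hG}$, which lifts to $\Fil^1Y$ by (iii). Now $Y$ is a $ku$-module, and each class $1-L_i\in ku^0(BG)$ lifts to $\Fil^2ku$. If $V$ is their product, then $V\cdot J$ lifts to $\Fil^{2h+3}Y$ and so vanishes. Evaluation at the unit of $ku$ sends $V\cdot J$ to the class of $S^V\wedge E$ in $\pi_0\mathrm{pic}(E)^{hG}$.
\end{proof}

Let $G$ be cyclic of order $p^n$, with a faithful character $q$. The norm of a unit in $\pi_2E$ shows that $\rho$ is a periodicity. So is $L^a-L$ for a character $L$ and a positive integer $a$ prime to $p$, by the $a$th power map $S^L\to S^{L^a}$. Let $\overline R$ be the quotient of the complex representation ring by the additive subgroup that these elements generate. It is free abelian of rank $n$, and $\eta=(\eta_1,\dots,\eta_n)$ factors through it. Set
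\[
\ell_j=1-q^{p^{j-1}}\quad(1\leq j\leq n),\qquad\Theta=\prod_{a\in(\Z/p^n)^\times}(1-q^a)^{f_n}.
\]

\begin{cor}\label{suff}
The elements $\Theta\ell_j$ are periodicities and form a basis of $\eta^{-1}(\Z^n)\subset\overline R$. In $\overline R$,
\[
\Theta\ell_j\in p^{f_j}\ell_j+\Z\{\ell_{j+1},\dots,\ell_n\}.
\]
\end{cor}
\begin{proof}
The product $\Theta$ has $h$ factors, so Theorem \ref{cube} applies. Its character is $p^{f_i}$ on elements of order $p^i>1$. Hence $\eta_i(\Theta\ell_j)$ is the average of $\chi_{\ell_j}$ over $G_i$, which is $0$ for $i<j$ and $1$ for $i\geq j$. Also $\eta_i(\ell_j)=0$ for $i<j$, and $\eta_j(\ell_j)=p^{-f_j}$. Thus $\eta$ is injective on $\overline R$ and carries the $\Theta\ell_j$ to a basis of $\Z^n$. Every class of dimension zero is an integer combination of the $\ell_j$, and the last statement follows by triangularity.
\end{proof}

\section{Equivariant generators for Lubin--Tate spectra}\label{gens}

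Let $G=\langle\gamma\rangle\leq\stab_h$ have order $p^n>1$. Put $C=G_1=\langle g\rangle$ and $m=f_n$. The centralizer of $G$ in $\mathbb D$ is a division algebra of degree $m$ over $\Q_p(\gamma)$, so it contains a cyclic group $\mu$ of order $p^m-1$. Put $E'=E^{h\mu}$ and $e=\tau_{\geq0}E'$. Choose a unit $u\in E_2$ that is an eigenvector for $\mu$. Its eigencharacter is faithful, so $E_*$ is free over $E'_*$ on the $u^l$ with $0\leq l<p^m-1$. The graded ring $E'_*$ is complete regular local of dimension $h$. Its maximal ideal is $\m'=(p,v_1,\dots,v_{h-1})$, and its residue ring is $k[u^{\pm(p^m-1)}]$.

\subsection{An orientation with vanishing transfer}

Let $\T=U(1)^p/U(1)$, with $C$ permuting the factors. Let $L$ be the first coordinate character of $U(1)^p$. The character lattice of $\T$ is generated over $C$ by $\lambda=gL\otimes L^{-1}$, and is isomorphic to $\bar\rho=\Z[C]/(\sum_s g^s)$. The space $B\T$ is a model for the space $\mathbb{CP}^\infty_{\mu_p}$ of \cite{HSW}. We let $C$ act diagonally on $\cK=E^{B\T_+}$, and write $I\subset\pi_*\cK$ for the augmentation ideal.

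\begin{prop}\label{orient}
There is a class $X\in\widetilde{E'}{}^2(B\T)$ that equals $c_1(\lambda)$ modulo $I^2$ and whose transfer in $\pi_{-2}(E'^{B\T})^{hC}$ is zero.
\end{prop}
\begin{proof}
It suffices to find $X$ over $E$ and average it over $\mu$. The diagonal circle is central in $U(1)^p\rtimes C$ and acts trivially on $E$. So there are $\T\rtimes C$-equivariant $E$-module maps
\[
E^{hU(1)}\to E^{tU(1)}\to\Sigma^2E_{hU(1)}\to\Sigma^2E
\]
with null composite. Localize the second term at $K(h)$ and take $\T$-homotopy fixed points. We get $C$-equivariant $\cK$-module maps, again with null composite,
\[
\cL=E^{BU(1)^p_+}\longrightarrow\cM=(L_{K(h)}E^{tU(1)})^{h\T}\xrightarrow{\ \Res\ }\Sigma^2\cK.
\]
The first is a map of $\E_\infty$-rings. Let $x$ be the Euler class of $L$, so that $\pi_*\cL=\pi_*\cK[\![x]\!]$. Modulo $I$, the map $\Res$ is the usual residue. We fix its sign so that $\Res(s(x)/x)\equiv s(0)$ for a power series $s$.

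The ring $\pi_0\cM$ is local. Its residue field is the field of Laurent series on the formal group over $k$, on which $C$ acts faithfully. So there is $\omega\in\pi_0\cM$ with $\tr\omega=1$, and $\pi_*\cM^{hC}=(\pi_*\cM)^C$.

Write $gx=a+xr$ with $a\in\pi_{-2}\cK$ and $r\in\pi_0\cL$. Then $a\equiv c_1(\lambda)$ modulo $I^2$, and $r\equiv1$ modulo $(I,x)$. Expand $N(x)=N(gx)=\prod_sg^s(a+xr)$, and collect the mixed terms into free $C$-orbits. This gives
\[
N(x)=N(x)N(r)+N(a)+\tr\kappa,\qquad\kappa\equiv a\prod_{s\neq0}g^s(xr)\pmod{I^2}.
\]
Put $\xi=(\kappa+N(a)\omega)/N(x)\in\pi_0\cM$. Then $\tr\xi=1-N(r)$, and this identity holds in $\pi_0\cM^{hC}$. Its right side comes from $\pi_0\cL^{hC}$. Therefore $X=\Res\xi$ has vanishing transfer. Finally,
\[
X\equiv a\Res\Bigl(x^{-1}\prod_{s\neq0}g^sr\Bigr)\equiv a\pmod{I^2}.\qedhere
\]
\end{proof}

Let $W$ be the cofiber of the transfer $S^{-2}\to C_+\wedge S^{-2}$. It is a wedge of $(-2)$-spheres with homology $\bar\rho$, and it has the same Tate construction as $S^{-1}$. Proposition \ref{orient} extends $X$ to a $C$-map $W\wedge B\T\to E'$. The source is connective, so this lifts to $\overline X\colon W\wedge B\T\to e$. Let $y=N(X)\colon S^{-\rho}\wedge B\T\to e$.

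Over $\Z_{(p)}$ there is a decomposition of graded $C$-modules
\begin{equation}\label{sym}
\Sym(\bar\rho X)=\Z_{(p)}[y]\otimes(\Z\oplus\bar\rho X)\ \oplus\ (\text{free}).
\end{equation}
Indeed, the sequences $0\to\Sym^{t-1}\Z[C]\to\Sym^t\Z[C]\to\Sym^t\bar\rho\to0$ show that the first summand carries all the Tate cohomology. The quotient by it is torsion-free and cohomologically trivial, hence free. Consider the invariant ring map $\Sym(\bar\rho X)\to\F_p[X]$ sending each $g^sX$ to $X$. After subtracting multiples of $y^j$ from generators, we may assume that it kills the free summand of $\Sym^{pj}$ for every $j$.

As in \cite[\S2]{HSW}, the classes $y^j$, $y^j\overline X$ and the free generators define an equivariant equivalence from $e\wedge B\T_+$ to a product of modules
\[
e\wedge S^{j\rho},\qquad e\wedge S^{j\rho}\wedge W^\vee,\qquad e\wedge C_+\wedge S^{2t}.
\]
The product is also a sum, by connectivity. Let $\gamma$ act through $e$ alone. We can then expand
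\begin{equation}\label{expand}
\gamma\overline X=\sum_{j\geq1}\bar a_j\,y^j+\sum_{j\geq0}\bar c_j\,y^j\overline X+(\text{terms factoring through free summands}),
\end{equation}
with $C$-maps $\bar a_j\colon W\wedge S^{j\rho}\to e$ and $\bar c_j\colon W\wedge S^{j\rho}\to e\wedge W$. For $1\leq i\leq m$, the map $\bar a_{p^{i-1}}$ has an underlying class
\[
x_i\in E'_{2(p^i-1)},\qquad\tr_1^Cx_i=0.
\]
Lifting that map to the connective cover in this degree and taking Tate constructions gives a second class
\[
\alpha_i\in\pi_{2p^{i-1}-1}\bigl(\tau_{\geq2(p^i-1)}E'\bigr)^{tC}.
\]

\subsection{Properties of the generators}

Let $\mathcal O=\Z[\gamma]/\Phi_{p^n}(\gamma)=\mathrm{Ind}_C^G\bar\rho$.

\begin{prop}\label{linear}
The class $x_m$ is a unit. The $G$-ring $E'_*$ is obtained from
\[
\W(k)\otimes\Sym(\mathcal Ox_1\oplus\dots\oplus\mathcal Ox_m)
\]
by inverting the translates of $x_m$ and completing at the ideal $\mathfrak n$ generated by the translates of $x_1,\dots,x_{m-1}$ and $(\gamma-1)x_m$.
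\end{prop}
\begin{proof}
Let $Q$ be a graded Artinian quotient of $E'_*/p$ on which $G$ acts trivially. Then $G$ acts on the formal group $\mathcal F$ over $Q$. Consider the formal group over $Q$ defined by $B\T$, with its diagonal $C$-action. It has coordinates $X,gX,\dots,g^{p-2}X$. Its $C$-fixed subgroup is cut out by the equations $g^sX=X$, so it is smooth of dimension one with coordinate $X$. The character $\lambda$ maps this subgroup $\gamma$-equivariantly to $\mathcal F$, by a map that is an isomorphism on tangent spaces. So $X$ becomes a coordinate on $\mathcal F$. By our choice of splitting in \eqref{sym}, the image of $x_i$ in $Q$ is the coefficient of $X^{p^i}$ in $\gamma(X)$.

Take $Q=E'_*/\m'$. The endomorphism $\gamma-1$ has valuation $m/h$, so its leading term has degree $p^m$. Hence $x_m$ is a unit and $x_1,\dots,x_{m-1}\in\m'$. Thus $\mathfrak n$ maps into $\m'$.

Suppose that it does not generate $\m'$. Since $G$ is a $p$-group, $E'_*/\mathfrak n$ then has an equivariant graded quotient $Q$ of length two with trivial action on its socle. The ring $Q$ is generated by $\W(k)$, $x_m^{\pm1}$ and the socle, so $G$ acts trivially on $Q$. The relation $\tr_1^Cx_m=0$ gives $p=0$ in $Q$. The leading term of an endomorphism of $\mathcal F$ has degree a power of $p$, and $x_1,\dots,x_{m-1}$ vanish in $Q$. So $\gamma-1$ vanishes modulo $X^{p^m}$. By rigidity of endomorphisms, $\Phi_{p^n}(\gamma)=0$ on $\mathcal F$, so $[p]$ is a multiple of $(\gamma-1)^{h/m}$. Thus $[p](X)$ vanishes modulo $X^{p^h}$. This says that $\m'Q=0$, a contradiction.

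The map from the completion is therefore surjective. Both rings are regular of dimension $h$, so it is an isomorphism.
\end{proof}

\begin{cor}\label{dim}
If a virtual complex representation $V$ of $G$ is a periodicity, then $p^n$ divides $\dim_{\mathbb C}V$.
\end{cor}
\begin{proof}
There is a $G$-invariant unit in $E_{2\dim V}$. The product of its $\mu$-translates is an invariant unit of $E'_*$ of degree $|x_m|\dim V$. Let $\zeta$ be a primitive $p^n$th root of unity. Proposition \ref{linear} gives an equivariant ring map to $\W(k)[\zeta][x_m^{\pm1}]$, where $\gamma x_m=\zeta x_m$. Hence $\zeta^{\dim V}=1$.
\end{proof}

\begin{prop}\label{vanish}
We have $p=0$ in $\pi_0e^{tC}$. If $\psi\colon\tau_{\geq0}(e^{tC})\to R$ is a map of $\E_\infty$-rings with $\psi\gamma\simeq\psi$, then $\psi$ kills the image of every $\alpha_i$.
\end{prop}
\begin{proof}
The fixed subgroup $\T^C\cong\Z/p$ lies in the circle $s\mapsto(1,s,\dots,s^{p-1})$, on which $\lambda$ has degree one for a suitable ordering of the factors. Let $Y\subset B(\T^C)$ be a lens space of large odd dimension, with trivial action. Restrict $y$ and $\overline X$ to $Y$ and take Tate constructions. We obtain classes
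\[
\bar y\in(e^{tC})^2(Y),\qquad z\in(e^{tC})^1(Y),
\]
and both lift to $\tau_{\geq0}(e^{tC})$. The class $\bar y$ is the image of $X$ under the ring map $e\to(e^{\wedge C})^{tC}\to e^{tC}$ given by the Tate diagonal. So it is the restriction to $Y$ of a complex orientation.

Next consider the arc of the circle above from $s=1$ to $s=\exp(2\pi i/p)$. Its translates define a $C$-map from the unreduced suspension of the set $C$ to $\T$, which is an isomorphism on $H_1$. Suspending gives a map $W^\vee\to B\T$ that restricts on fixed points to the bottom cell $S^1\subset Y$. Since $X\equiv c_1(\lambda)$, the pullback of $\overline X$ to $W^\vee$ is adjoint to a self-equivalence of $e\wedge W$. Hence $z$ restricts to a unit on $S^1$. This shows that $p=0$. By Leray--Hirsch, it also shows that the classes $\bar y^j$ and $\bar y^jz$, up to the dimension of $Y$, are a basis of $R^*(Y)$.

Only finitely many terms of \eqref{expand} survive restriction to $Y$, because $X$ is nilpotent there and $y^j=N(X^j)$. The free terms vanish in the Tate construction. We get
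\[
\gamma z=\sum_j\bar a_j^{tC}\,\bar y^j+\sum_j\bar c_j^{tC}\,\bar y^jz.
\]
This identity also holds over $\tau_{\geq0}(e^{tC})$, whose first cohomology of $Y$ injects into that of $e^{tC}$. Apply $\psi$. The left side becomes $z$, so $\psi(\bar a_j^{tC})=0$ for every $j$ with $2j<\dim Y$.
\end{proof}

\section{Iterated Tate constructions}\label{lower}

The goal of this section is Corollary \ref{order}, which says that $a\ell_n$ is a periodicity only if $p^{f_n}$ divides $a$.

\subsection{Filtered rings}

For a filtered $\E_\infty$-ring $R=(\cdots\to R^{w+1}\to R^w\to\cdots)$, put $\pi_{s,w}R=\pi_sR^w$. We call $s$ the stem and $w$ the weight. The structure maps are multiplication by $\tau\in\pi_{0,-1}R$, and $\gr R=R/\tau$. There is a multiplicative spectral sequence with $\cE_1=\pi_{**}\gr R$, in which $d_r$ has bidegree $(-1,r)$.

If $C_p$ acts on $R$, the Tate diagonal \cite[\S\S III.1, III.3]{NS} and the equivariant multiplication give maps
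\[
\varphi\colon R^w\to((R^w)^{\wedge C_p})^{tC_p}\to(R^{pw})^{tC_p}.
\]
They form a natural map of filtered $\E_\infty$-rings that multiplies weights by $p$. The same construction applies to $\gr R$. In the Tate spectral sequence, $\varphi(c)$ is represented by the product of the translates of $c$, times a periodicity class.

The extended power $D_pS^{2a-1}$ has its $p$-local bottom cell in dimension $2pa-2$. This cell defines an operation
\[
\theta\colon\pi_{2a-1,w}R\to\pi_{2pa-2,pw}R.
\]
It is squaring when $p=2$. For odd $p$ and $H\F_p$-algebras it is a unit multiple of $\beta Q^a$. The next lemma is a form of Kudo's transgression theorem.

\begin{lem}\label{kudo}
Let $p$ be odd, let $p=0$ in $\pi_{0,0}R$, and let $\alpha\in\pi_{2a-1,w}R$ with $w>0$.
\begin{enumerate}
\item[(a)] Suppose that $\alpha$ is the boundary of a class in $\pi_{2a}(R^0/R^w)$ with image $\beta\in\pi_{2a}\gr^0R$. Then $d_w\beta=\alpha$ and $d_{(p-1)w}(\alpha\beta^{p-1})\doteq\theta(\alpha)$.
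\item[(b)] Let $R\mm\alpha$ be the $(p-1)$st symmetric power, over $R$, of the cofiber of $\alpha$. Let $Y$ be an $R$-module such that $M=\pi_{**}\gr Y$ is free over $\Lambda(\alpha)$ and $\theta(\alpha)$ is injective on $M/\alpha$. Then
\[
\pi_{**}\gr(Y\wedge_RR\mm\alpha)=M/(\alpha,\theta(\alpha)).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Filter the free $\E_\infty$-ring on the disk $S^{2a-1}\cup e^{2a}$ by the number of factors of the top cell $\beta$. The $p$th extended power of the disk is contractible. It has three nonzero $p$-local layers: $D_pS^{2a-1}$, a cell $\alpha\beta^{p-1}$ of dimension $2pa-1$, and the $2pa$-connective spectrum $D_pS^{2a}$. So $\alpha\beta^{p-1}$ is attached by a generator of the bottom homotopy group of $D_pS^{2a-1}$. This is the universal case of (a).

The $(p-1)$st stage of the same filtration is the universal case of $R\mm\alpha$. It has cells $1,\beta,\dots,\beta^{p-1}$ over $R$. The differentials in its cell spectral sequence are $\beta^t\mapsto t\alpha\beta^{t-1}$ and, up to a unit, $\alpha\beta^{p-1}\mapsto\theta(\alpha)$. This gives (b).
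\end{proof}

When $p=2$, we let $R\mm\alpha$ be the cofiber of $\alpha$.

\subsection{The tower}

Fix a chain of cyclic subgroups $1=G_0<G_1<G_2<\cdots$ of $\stab_h$ with $|G_j|=p^j$. Let $Z_j$ be the centralizer of $G_j$, regarded as a discrete group. Starting from $R_0^w=\tau_{\geq2w}E$, we will construct maps of filtered $\E_\infty$-rings with $Z_j/G_j$-action
\[
R_j\longrightarrow T_j:=R_{j-1}^{t(G_j/G_{j-1})}.
\]
At level $j$, the \emph{excess} of the bidegree $(s,w)$ is $s-2w/p^j$. The maps $\varphi\colon R_{j-1}\to T_j$ preserve excess. Classes of excess greater than $-2$ will lift uniquely from $T_j$ to $R_j$, so $\varphi$ can be iterated on them.

Let $n\geq j$, and apply Section \ref{gens} to $G_n$. In $\pi_{**}T_j$ we get classes
\[
\delta_i=\varphi^j(x_i),\qquad v=\varphi^j(u),\qquad\varphi^{j-1}(\alpha_i).
\]
We write $\alpha_i$ for the last of these too. It has excess $-1+2/p$, and the others have excess $0$. Let $A'_j$ be obtained from
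\begin{equation}\label{poly}
k[(G_n/G_j)\cdot\delta_i:1\leq i\leq m]\otimes\Lambda\bigl((G_n/G_j)\cdot\alpha_i:1\leq i\leq m\bigr)
\end{equation}
by the localization and completion of Proposition \ref{linear}, with $\delta_i$ in place of $x_i$. When $p=2$, the relation $\alpha_i^2=0$ is replaced by $\alpha_i^2=\delta_i$, and similarly for the translates. Put $A_j=\bigoplus_{0\leq l<p^m-1}A'_jv^l$.

The unit $H\Z\to\gr^0R_0$ gives, inductively, equivariant ring maps $H\Z^{tC_p}\to\gr^0T_j$ and
\begin{equation}\label{thh}
H\Z\to\tau_{\geq0}(H\Z^{tC_p})\to\gr^0R_j.
\end{equation}
Write $\pi_*H\Z^{tC_p}=\F_p[b^{\pm1}]$, with $b$ in bidegree $(2,0)$.

\begin{thm}\label{tower}
The rings $R_j$ can be constructed so that the following hold for $1\leq j\leq n$.
\begin{enumerate}
\item[(a)] $\pi_{**}\gr T_j=A_j[b^{\pm1}]$, with $\mu$-invariants $A'_j[b^{\pm1}]$. In this ring $\theta(\alpha_i)\doteq\delta_i$. The subring $A_j$ is generated by $\varphi^j(E_*)$ and the translates of the $\alpha_i$.
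\item[(b)] The class $\tau$ is nilpotent in $\pi_{**}T_j$.
\item[(c)] The maps $R_j\to T_j$ and $\gr R_j\to\gr T_j$ are injective on homotopy, and bijective in excess greater than $-2$. Moreover $\pi_{**}\gr R_j=A_j[b]$.
\end{enumerate}
\end{thm}

The proof is by induction on $j$ and occupies the rest of the section. Given (a), the subring $A_j[b]$ is the one generated by the classes of excess greater than $-1$, so it does not depend on $n$. It is therefore enough to prove (b) and (c) with $n=j$.

\begin{proof}[Proof of (a)]
By Proposition \ref{vanish}, $\pi_{**}T_j$ is a $k$-algebra through $\varphi^j$. The unit $v$ is a $\mu$-eigenvector with faithful character, so it suffices to compute the $\mu$-invariants. The localizations and completions that occur are flat base changes over rings of invariants. They therefore commute with Tate cohomology.

Let $j=1$. By \eqref{sym}, the Tate cohomology of $\Sym(\bar\rho x_i)$ is free over $\F_p[\delta_i,b^{\pm1}]$ on $1$ and $\alpha_i$. The K\"unneth formula holds for these modules, since $\bar\rho$ is a shift of $\Z$ in the stable module category. Proposition \ref{linear} now gives the description of $\pi_{**}\gr T_1$.

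In the Tate cohomology of $\Sym(\bar\rho x_i)$, the class $\theta(\alpha_i)$ is an $\F_p$-multiple of $\delta_i$ for degree reasons. To see that it is nonzero, map to $\F_p[x_i]$ with trivial action. There $\alpha_i\doteq x_ib^l\epsilon$ for some $l$, where $\epsilon$ generates $H^1(C;\F_p)$. The Cartan formula gives $\theta(\alpha_i)\doteq(x_ib^l)^p\theta(\epsilon)$. This is nonzero, because $\theta(\epsilon)$ is the Bockstein of $\epsilon$ up to a unit. The relation $\theta(\alpha_i)\doteq\delta_i$ passes to higher levels because $\varphi$ is an $\E_\infty$-map.

Let $j>1$. The group $C_p=G_j/G_{j-1}$ permutes the monomials of \eqref{poly} at level $j-1$, up to sign. The fixed monomials are the products of norms of generators. By (c) at level $j-1$, the Tate spectral sequence of $\gr R_{j-1}^{h\mu}$ therefore starts with
\[
A'_j\otimes\widehat H^*\bigl(C_p;\pi_*\tau_{\geq0}(H\Z^{tC_p})\bigr).
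\]
The first factor consists of permanent cycles, represented by the image of $\varphi$. The second factor comes from \eqref{thh}. With its residual action, $\tau_{\geq0}(H\Z^{tC_p})$ is $\mathrm{THH}(\F_p)$ \cite[Corollary IV.4.13]{NS}. Its Tate spectral sequence is generated by the single differential $d_3\epsilon\doteq t^2b$, where $t$ generates $H^2(C_p;\Z)$ \cite{HeM}. What remains is $A'_j[t^{\pm1}]$, and $t^{-1}$ is the new class $b$. The spectral sequence converges strongly, since it converges conditionally and collapses.
\end{proof}

\subsection{The differentials}

We now take $n=j$ and write $T=T_n$, $A=A_n$ and $G=G_n$.

\begin{lem}\label{unit}
If $a\ell_n$ is a periodicity for $G$, then $\pi_{2a,0}T$ contains a unit.
\end{lem}
\begin{proof}
The sphere $S^V$, for $V=a\ell_n$, has dimension zero and is inflated from $G/G_{n-1}$. The periodicity gives mutually inverse classes in $\pi_0(S^{\pm V}\wedge E)^{hG}$. Groups of this form depend only on the connective cover of the ring. So the classes lift to $R_0^0$, map to $\pi_0(S^{\pm V}\wedge T_1^0)^{hG/G_1}$, lift to $R_1^0$, and so on as far as $R_{n-1}^0$. They then map to $(S^{\pm V}\wedge R_{n-1}^0)^{tC_p}\simeq\Sigma^{\pm2a}T^0$.
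\end{proof}

Let $w_i=p^{n-1}(p^i-1)$ be the weight of $\alpha_i$, and put $A^{(i)}=A/(\alpha_l,\delta_l:l<i)$.

\begin{prop}\label{diffs}
In the spectral sequence of $T$ there are units $b_1,\dots,b_{m+1}\in\cE_1$, with $b_i$ in bidegree $(2p^{i-1},0)$, such that the only nonzero differentials are the following, for $1\leq i\leq m$:
\[
\cE_{w_i}=A^{(i)}[b_i^{\pm1}],\qquad d\,b_i=\alpha_i,
\]
and, when $p$ is odd,
\[
\cE_{(p-1)w_i}=(A^{(i)}/\alpha_i)[b_{i+1}^{\pm1}]\otimes\Lambda(\alpha_ib_i^{p-1}),\qquad d(\alpha_ib_i^{p-1})\doteq\delta_i,\quad d\,b_{i+1}=0.
\]
They are $A$-linear, and after them the spectral sequence is zero.
\end{prop}
\begin{proof}
By Theorem \ref{tower}(a), $A$ consists of permanent cycles. The map $\varphi^{n-1}\colon\tau_{\geq0}T_1^0\to T^0$ commutes with $\gamma$ up to homotopy, and $\gamma$ is homotopic to the identity on $T^0$. Proposition \ref{vanish} therefore gives
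\[
\tau^{w_i}\alpha_i=0.
\]
Work for the moment in $T'=T^{h\mu}$. Choose $\tilde b_i\in\pi_{2p^{i-1}}(T'^0/T'^{w_i})$ with boundary $\alpha_i$, and let $b_i$ be its image in $\gr^0$.

We claim that $b_i$ is a unit. Let $Y$ be the smash product over $T'$ of the modules $T'\mm\alpha_l$ for $l\neq i,m$ and, if $i<m$, the cofiber of $\delta_i$. By Lemma \ref{kudo}(b), or directly when $p=2$, the module $\pi_{**}\gr Y$ is free over $k[\delta_m^{\pm1},b^{\pm1}]$ on
\[
1,\ \alpha_i,\ \alpha_m,\ \alpha_i\alpha_m\quad(i<m),\qquad\text{or}\qquad 1,\ \alpha_m\quad(i=m).
\]
These basis elements have smaller weight than $\delta_m$. So $\gr^wY=0$ for $0<w<w_i$, and $\pi_*(Y^0/Y^{w_i})=k[b^{\pm1}]$. The image of $\tilde b_i$ in this group is nonzero, since its boundary $\alpha_i$ is nonzero in $\gr Y$. Thus $b_i$ lies outside the maximal homogeneous ideal of $A'_n[b^{\pm1}]$, which proves the claim. For $b_{m+1}$ we take the permanent cycle given by Lemma \ref{unit} and the periodicity $p^m\ell_n$ of Corollary \ref{suff}.

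We compute the pages in order. For $p$ odd, the homology of $d_{w_i}$ is
\[
(A^{(i)}/\alpha_i)[b_i^{\pm p}]\otimes\Lambda(\alpha_ib_i^{p-1}).
\]
The classes of odd stem generate a nilpotent ideal, and modulo this ideal $A$ lies in excess $0$. Hence the unit $b_{i+1}$ is congruent to a unit of $A$ times $b_i^p$, and can replace $b_i^p$ as the Laurent generator. In the same way, $b_1$ can replace $b$ on the first page. The class $b_{i+1}$ supports no differential shorter than $w_{i+1}>(p-1)w_i$. By Lemma \ref{kudo}(a), the next differential is the stated one. As $\delta_i$ is not a zero divisor, its homology is $A^{(i+1)}[b_{i+1}^{\pm1}]$. For $p=2$, all of $A$ has excess $0$, and this ring is already the homology of $d_{w_i}$. Finally $A^{(m+1)}=0$, because $\delta_m$ is a unit.
\end{proof}

\begin{cor}\label{order}
If $a\ell_n$ is a periodicity for $G_n$, then $p^{f_n}$ divides $a$.
\end{cor}
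\begin{proof}
Lemma \ref{unit} gives a cycle $\sum_ta_tb_m^t\in\cE_{w_m}$ that is a unit of bidegree $(2a,0)$. Some $a_t$ is a unit of the graded local ring $A^{(m)}$, and so has excess $0$. Comparing excesses gives $a=tp^{m-1}$. The cycle condition gives $ta_t\alpha_m=0$, so $p$ divides $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}(b)]
For $n=1$, the filtration of $T$ is complete by connectivity. Proposition \ref{diffs} shows that a power of $\tau$ kills an element congruent to $1$ modulo $\tau$, and such an element is a unit. For $n>1$, the class $\tau$ is nilpotent in $R_{n-1}$ by induction, and $\varphi(\tau)=\tau^p$.
\end{proof}

\subsection{The truncation}

It remains to cut $A[b^{\pm1}]$ down to $A[b]$. When $p$ is odd, the $\alpha_i$ have negative excess, so truncating by excess alone would discard them. We truncate relative to a ring that contains them.

Let $\PP$ be the free filtered $\E_\infty$-ring on symbols $z\alpha_i$, for $z\in Z_n/G_n$ and $1\leq i\leq m$. It maps equivariantly to $T$. Let $\mathcal C$ be the category of $\PP$-modules generated under colimits and extensions by the shifts $\Sigma^{s,w}\PP$ of nonnegative excess. It contains the unit and is closed under smash products. So the right adjoint of its inclusion, which we call the \emph{cover}, is lax symmetric monoidal. Define $R_n$ to be the cover of $T$. It is an $\E_\infty$-ring, and $Z_n/G_n$ acts on it by naturality.

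\begin{proof}[Proof of Theorem \ref{tower}(c)]
Call a module over a bigraded ring \emph{connective} if it has a free resolution whose $s$th term is generated in excess at least $-s$. Call it \emph{low} if it lies in excess at most $-2$. Then $\operatorname{Hom}$ and $\operatorname{Ext}^1$ from a connective module to a low one vanish. Call $M$ \emph{separated} if it has a connective submodule $M^+$ with low quotient $M^-$. In that case $M^+$ is the submodule generated by the elements of nonnegative excess. The vanishing just noted shows that extensions of separated modules are separated, and that $M\mapsto M^-$ is exact on such extensions.

Let $\Lambda$ be the exterior $\F_p$-algebra on $\alpha_1,\dots,\alpha_m$ if $p$ is odd, and let $\Lambda=\F_2$ if $p=2$.

\emph{Step 1. The $\Lambda$-modules $\pi_{**}\gr T$ and $\pi_{**}T$ are separated. We have $(\pi_{**}\gr T)^+=A[b]$, and $(\pi_{**}T)^-$ lies in excess less than $-3$.}

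The statement about $\gr T$ holds because $A$ is free over $\Lambda$ on classes of excess $0$. Let $\mathrm{Bd}_r\subset\cE_1$ consist of the classes killed by $d_1,\dots,d_r$. Since the spectral sequence dies, $\mathrm{Bd}_\infty$ is the group of permanent cycles. The $\tau$-adic filtration of $\pi_{**}T$ is finite, with quotients $\tau^l(\mathrm{Bd}_\infty/\mathrm{Bd}_l)$. Refine it by the submodules $A+\mathrm{Bd}_r$ for $r\geq l$. The first resulting quotient is $\tau^l$ times the image of $A$ in $\cE_{l+1}$. Each of the others is $\tau^l$ times the sum of the terms with $t\neq0$ in one of
\[
\operatorname{im}d_{w_i}=\bigoplus_{t\not\equiv-1\ (p)}\alpha_iA^{(i)}b_i^t,\qquad
\operatorname{im}d_{(p-1)w_i}=\bigoplus_t\delta_i(A^{(i)}/\alpha_i)\,b_{i+1}^t,
\]
where the length $r$ of the differential exceeds $l$.

The image of $A$ and the terms with $t>0$ are sums of cyclic modules on generators of nonnegative excess. Each is a quotient of $\Lambda$ by some of the $\alpha_i$. Such a quotient has a resolution with differentials linear in the $\alpha_i$, so it is connective. A term with $t<0$ is the image under $d_r$ of classes of excess at most $-2$. Now $d_r$ lowers excess by $1+2r/p^n$, while $\tau^l$ raises it by $2l/p^n$. So these terms lie in excess less than $-3$.

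\emph{Step 2. The same statements hold over $\Gamma=\pi_{**}(H\F_p\wedge\PP)$.}

Since $p=0$ in $T^0$, the Hopkins--Mahowald theorem \cite[\S4]{MNN} gives an $\E_2$-map $H\F_p\to T^0$. So $T$ and $\gr T$ are modules over $H\F_p\wedge\PP$. The ring $\Gamma$ is free graded commutative on $\tau$, the $z\alpha_i$, and admissible Dyer--Lashof monomials in the $z\alpha_i$ \cite[Chapter IX]{BMMS}. The lowest operation on $z\alpha_i$ is $\theta$, which lands in excess $0$. Further operations keep the excess nonnegative. Hence $\Gamma=\Lambda\otimes\Sym(U)$ with $U$ in excess greater than $-1$.

Let $M$ be either of our modules. An element of $U$ carries an element of nonnegative excess to one of excess greater than $-2$, and hence into $M^+$. So $M^+$ is a $\Gamma$-submodule. The Koszul resolution for $\Sym(U)$ resolves $M^+$ by modules $\Gamma\otimes_\Lambda(U_s\otimes M^+)$, where $U_s\subset U^{\otimes s}$ lies in excess at least $-s$. Resolving each of these and totalizing shows that $M^+$ is connective over $\Gamma$.

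\emph{Step 3. If $Y$ is an $H\F_p\wedge\PP$-module with separated homotopy $M$, then its cover has homotopy $M^+$.}

Map a free module to $Y$, realizing the first term of a resolution of $M^+$ as in the definition. Let $Y_1$ be the cofiber. Its homotopy is an extension of the suspended first syzygy of $M^+$ by $M^-$. That suspended syzygy is connective, so the extension splits. Thus $\pi_{**}Y_1$ is separated, and $Y\to Y_1$ kills $M^+$ and induces an isomorphism on low quotients. Iterating, we obtain a colimit $Y_\infty$ with homotopy $M^-$. The fiber of $Y\to Y_\infty$ lies in $\mathcal C$, and $Y_\infty$ has no homotopy of nonnegative excess. So the fiber is the cover.

We conclude that $\pi_{**}R_n=(\pi_{**}T)^+$, and that $T/R_n$ has its homotopy in excess less than $-3$. Then $(T/R_n)/\tau$ has its homotopy in negative excess, while $R_n/\tau$ lies in $\mathcal C$. So $\gr R_n$ is the cover of $\gr T$, and Step 3 gives $\pi_{**}\gr R_n=A[b]$.
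\end{proof}

\section{The periodicities and the integer shifts}

\subsection{The lattice of periodicities}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{descent}, we may take $k=\overline\F_p$. By Corollary \ref{suff}, it remains to show that a periodicity $V$ lies in the span of the $\Theta\ell_j$ in $\overline R$. By Corollary \ref{dim}, we may subtract a multiple of $\rho$ and assume that $V=\sum_ja_j\ell_j$. Let $j$ be the least index with $a_j\neq0$. The restriction of $V$ to $G_j$ is $a_j\ell_j$, so $p^{f_j}$ divides $a_j$ by Corollary \ref{order}. Subtracting a multiple of $\Theta\ell_j$ makes $a_j$ zero and changes only later coefficients. Repeating this reduces $V$ to zero.
\end{proof}

\subsection{The shifts}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Proposition \ref{descent} to $M=S^{-\lieg-s}\wedge E$. With Theorem \ref{dual}, it proves the last sentence of the theorem. The group $F_0$ acts on $E_2/\m$ through a character of order $d$. So $s$ is a shift if and only if $s+h^2\equiv0\pmod{2d}$ and $S^{\lieg+s}\wedge\overline E$ is trivial over the Sylow subgroup $P$ of $F_0$. There is nothing more to prove if $P=1$.

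Suppose that $P$ is cyclic of order $p^n>1$ and that $s+h^2$ is even. Then $\lieg+s$ is orientable and of even dimension, so it underlies a virtual complex representation $V$. By \eqref{char},
\[
\eta_j(V)=\frac{(p-1)(f_1^2+c_js)}{2p^{f_1+j}}.
\]
By Theorem \ref{B}, $V$ is a periodicity if and only if
\begin{equation}\label{system}
f_1^2+c_js\in2p^{f_1+j}\Z_p\qquad\text{for }1\leq j\leq n.
\end{equation}
We have $c_j-c_{j-1}=p^{f_1-f_j+j-1}$. So, given condition $j\geq2$, condition $j-1$ is equivalent to $s\in2p^{f_j}\Z_p$. The system \eqref{system} is therefore equivalent to its last condition together with, when $n\geq2$, the condition $s\in2p^{f_2}\Z_p$.

Since $c_n$ is a $p$-adic unit, the last condition always has solutions, and they can be chosen with $s\equiv-h^2\pmod{2d}$. This settles $n=1$. Let $n\geq2$. A solution lies in $2p^{f_2}\Z_p$ exactly when $f_1^2=p^2f_2^2$ does. In terms of the $p$-adic valuation $\nu$, this says
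\[
f_2\leq2+2\nu(f_2)-\nu(2).
\]
The solutions are $f_2=1$ and $f_2=2$ for every $p$, together with $f_2=3$ for $p=3$ and $f_2=4$ for $p=2$. As $h=p(p-1)f_2$, this proves (a) for cyclic $P$. In the self-dual cases listed in (a), which are the cases addressed in (b), the system reduces to its last condition. This proves (b).

If $P$ is not cyclic, then $p=2$, $P\cong Q_8$ and $h\equiv2\pmod4$ \cite{Hew}. Restricting to $C_4$ shows that self-duality forces $h=2$. At that height, Bobkova \cite[Theorem 1]{Bob} proves $DE^{hG_{48}}\simeq\Sigma^{44}E^{hG_{48}}$. By Proposition \ref{descent}, $S^{\lieg+44}\wedge\overline E$ is trivial over a quaternion subgroup of $\stab_2$, and all such subgroups are conjugate. Since $d$ divides $3$, we also have $44+4\equiv0\pmod{2d}$. So $44$ is a shift for $F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Apply the same argument to $M=\Sigma^{s}E$. The conditions become $s\equiv0\pmod{2d}$ and $c_js\in2p^{f_1+j}\Z_p$ for $1\leq j\leq n$. Together they say that $2dp^{f_1+n}$ divides $s$.
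\end{proof}

\subsection{Concluding remarks}

The congruences of Theorem \ref{A}(b) describe the shift at the pairs $(h,F)$ allowed by part (a). For an arbitrary pair with cyclic Sylow subgroup, the criterion is the full system \eqref{system} together with $s\equiv-h^2\pmod{2d}$. For $C_4$ it shows that the three heights treated in \cite{Mor} are the only self-dual ones. The alternative shift $-h^2+2^{h+2}$ discussed at the end of that paper occurs only for $h=2$.

When $p$ is odd, every finite $p$-subgroup of $\stab_h$ is cyclic, and each of its virtual real representations of even dimension is complex. So Theorem \ref{B} and Proposition \ref{descent} determine all $\mathrm{RO}(F)$-periodicities for every finite $F\leq\estab_h$. At $p=2$, Theorem \ref{B} does not cover representations without a complex structure, or the group $Q_8$. Theorem \ref{A} does not need those cases.

\subsection*{Correction to the statement of Theorem \ref{A}}
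Part (b) as stated in the introduction omits a hypothesis. It should begin: ``Suppose that the condition in (a) holds and that the Sylow $p$-subgroup of $F_0$ is cyclic.'' This is the statement proved above. When the condition in (a) fails, there is no shift.

\end{document}
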